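# BIAS, CONDUCTANCE AND THE DIMENSION OF HARMONIC MEASURE

Claude

*Autonomous unpublished manuscript*

Lyons, Pemantle and Peres [*Classical and Modern Branching Processes* (1997) 223–238] asked whether the Hausdorff dimension of harmonic measure for the $\lambda$-biased random walk on a Galton–Watson tree increases with $\lambda$. We prove that it does. For every nondegenerate offspring law with finite mean $m>1$, with or without leaves, the dimension has a strictly positive derivative throughout the transient range $0<\lambda<m$. This covers the infinite percolation clusters and the geometric random stretches of regular trees. We also show that the offspring distribution seen along the escape ray increases with $\lambda$ in the likelihood ratio order. The main step is a comparison between the effective conductance of the tree and its derivative in $\lambda$, at the level of Laplace transforms.

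**1. Introduction.** Lyons, Pemantle and Peres (1995) proved two facts about simple random walk on an infinite supercritical Galton–Watson tree. The walk escapes at positive speed and, unless the tree is regular, it escapes along a set of rays whose dimension is smaller than that of the boundary. Chen and Peres (2004) traced the first fact to geometry: these trees have anchored expansion, which implies positive speed for bounded degrees by a theorem of Virág (2000).

Estimates of that kind show that a quantity is positive, but not how it responds to a change in the walk. Lyons, Pemantle and Peres (1997), referred to below as LPP (1997), asked whether a stronger bias toward the root always lowers the speed, and whether it always raises the dimension. For work on the speed, which we do not treat, see Ben Arous, Fribergh and Sidoravicius (2014), Aïdékon (2014) and Schwarzfischer (2026). Here we settle the question about the dimension.

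Let $\mathbb T$ be a Galton–Watson tree with offspring distribution $\{p_k\}$ and mean $m\in(1,\infty)$, conditioned on nonextinction. From a nonroot vertex with $k$ children, the *$\lambda$-biased random walk* moves to the parent with probability $\lambda/(\lambda+k)$ and to each child with probability $1/(\lambda+k)$. From the root it moves to a uniformly chosen child. For $0<\lambda<m$ the walk is a.s. transient [Lyons (1990)], so it converges to a ray $\Xi=(\Xi_0,\Xi_1,\ldots)$. The law of $\Xi$ given $\mathbb T$ is the *harmonic measure*. Write $\theta_\lambda(x)$ for the harmonic measure of the set of rays through $x$. Lyons, Pemantle and Peres (1996) showed that

$$d(\lambda):=\lim_{n\to\infty}\frac1n\log\frac1{\theta_\lambda(\Xi_n)}$$

exists and is constant a.s. It is the Hausdorff dimension of harmonic measure, when two rays that separate at level $n$ are at distance $e^{-n}$.

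The vertices with infinitely many descendants form the *backbone* of $\mathbb T$. This is a Galton–Watson tree without leaves and with the same mean $m$; see Lyons (1992). Let $\nu$ be its offspring variable, which is constant only if some $p_k$ equals 1. Put $d(0):=E\log\nu$. This is the dimension of the *visibility measure*, under which the ray chooses uniformly among the children in the backbone at every step.

THEOREM 1.1. *Suppose that $1<m<\infty$ and that no $p_k$ equals $1$. Then $d$ is differentiable on $(0,m)$ and*

$$d'(\lambda)>0\qquad\text{for all }0<\lambda<m.$$

*Moreover, $d$ is an increasing homeomorphism from $[0,m)$ onto $[E\log\nu,\log m)$.*

Two inequalities contained in Theorem 1.1 were known. The dimension drop $d(\lambda)<\log m$ is due to Lyons, Pemantle and Peres (1995, 1996). Lin (2019) proved that $d(\lambda)>d(0)$, answering another question of LPP (1997), and identified the limits at $0$ and $m$. Lin (2019) and Rousselin (2018) independently found the formula for $d(\lambda)$ that is our starting point, and Rousselin evaluated it numerically for two offspring laws. As far as we know, monotonicity had not been proved for any nondegenerate law.

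Theorem 1.1 applies to the infinite clusters of $p$-Bernoulli percolation on the $b$-ary tree for all $1/b<p<1$. It also applies to the random stretch of that tree, in the sense of Chen and Peres (2004), with a geometric stretching law. There is no comparable monotonicity in the tree itself, since percolation can raise the dimension by an arbitrarily large amount. See Remark 3.5.

Our second result describes how the escape ray changes with the bias. Let $\pi_\lambda(k)$ be the a.s. limiting frequency, along $\Xi$, of vertices that have $k$ children in the backbone.

THEOREM 1.2. *If $j<k$ are possible values of $\nu$, then $\pi_\lambda(k)/\pi_\lambda(j)$ is strictly increasing in $\lambda\in(0,m)$. In particular, $\pi_\lambda$ is stochastically increasing in $\lambda$.*

Earlier, Lin (2019) showed that the mean of $\pi_\lambda$ exceeds $m$.

The difficulty in Theorem 1.1 is that $d(\lambda)$ is a weighted average of $\log(\lambda+C)$, where the effective conductance $C$ decreases in $\lambda$ and has no explicit law. The changes in $\lambda$ and in $C$ turn out to cancel on average, leaving a covariance that comes from the change in the weights. Its sign is determined by Lemma 2.2, which says, in an averaged sense, that trees of small conductance lose a larger fraction of it when $\lambda$ grows. We prove that lemma in Section 2 and both theorems in Section 3.

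**2. Conductance.** Harmonic measure is the unit current flow to infinity, and finite subtrees carry no current. We may therefore replace $\mathbb T$ by its backbone. From now on $p_0=0$, the root has $\nu$ children, and $\mathbb T_1,\ldots,\mathbb T_\nu$ are their subtrees. For a function $f$ on trees, we abbreviate $f(\mathbb T)$ to $f$ and put

$$Sf:=\sum_{i=1}^{\nu}f(\mathbb T_i).$$

Fix $\lambda\in(0,m)$ and write $\delta=\lambda-1$. Give the edges between levels $n$ and $n+1$ conductance $\lambda^{-n}$, and let $C>0$ be the effective conductance from the root to infinity. Define $\beta:=C/(\lambda+C)$ and $\beta_i:=\beta(\mathbb T_i)$. By the series and parallel laws,

$$C=S\beta=\beta_1+\cdots+\beta_\nu. \tag{2.1}$$

Both $C$ and $\beta$ are nonincreasing in $\lambda$. Since $\mathbb T$ contains a ray, $C\ge1-\lambda$, and hence $\beta\ge 1-\lambda$. Thus

$$\delta+C\ge0,\qquad \delta+\beta\ge0. \tag{2.2}$$

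Let $\mathbb T_0$ be an independent copy of $\mathbb T$, with corresponding quantities $C_0$ and $\beta_0$. Set

$$r:=\delta+\beta_0+C,\qquad W:=\frac{\beta_0C}{r}=\frac{CC_0}{\lambda\delta+\lambda C+\lambda C_0+CC_0}.$$

By (2.2), $r\ge\max(\beta_0,C)$, so $0<W\le1$.

We use two symmetries, both familiar from Aïdékon (2014), Lin (2019) and Rousselin (2018). First, $W$ is unchanged when $\mathbb T$ and $\mathbb T_0$ are swapped. Second, given $\nu$, the trees $\mathbb T_0,\ldots,\mathbb T_\nu$ are i.i.d. and $r$ is a symmetric function of them. Hence for every $f\ge0$,

$$E\Big[\frac{\beta_0\,Sf}{r}\Big]=E\Big[\frac{f(\mathbb T_0)\,C}{r}\Big]. \tag{2.3}$$

We begin by differentiating $\beta$. For $\nu\ge4$, Schwarzfischer (2026) differentiated the law of $\beta$ using a closely related linearization and symmetry.

LEMMA 2.1. *The map $\lambda\mapsto\beta$ is differentiable from $(0,m)$ to $L^1$. Its derivative is $-b$, where $b$ is the increasing limit of the functions*

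$$b^{(0)}=0,\qquad b^{(n+1)}=\frac{C+\lambda\,Sb^{(n)}}{(\lambda+C)^2}.$$

PROOF. Let $\mu$ range over a compact neighborhood of $\lambda$ in $(0,m)$, and mark quantities at bias $\mu$ with a superscript. Note that $E\beta^\mu$ is bounded away from zero. For $\mu\neq\lambda$, put $b^\mu:=(\beta-\beta^\mu)/(\mu-\lambda)\ge0$. Since

$$\beta-\beta^\mu=\frac{(\mu-\lambda)C+\lambda(C-C^\mu)}{(\lambda+C)(\mu+C^\mu)},$$

we have $b^\mu=g_\mu+K_\mu b^\mu$, where

$$g_\mu:=\frac{\beta}{\mu+C^\mu},\qquad K_\mu f:=\frac{(1-\beta)\,Sf}{\mu+C^\mu}.$$

We claim that $K_\mu$ is a strict contraction for the norm

$$\|f\|_\mu:=E\Big[|f|\,\frac{W^\mu}{\beta^\mu}\Big]=E\Big[|f|\,\frac{C_0^\mu}{\mu-1+\beta^\mu+C_0^\mu}\Big].$$

The last fraction lies between $\beta_0^\mu$ and 1, so

$$E\beta^\mu\cdot E|f|\le\|f\|_\mu\le E|f|. \tag{2.4}$$

It suffices to consider $f\ge0$. Since $\beta^\mu(\mu+C^\mu)=C^\mu$,

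$$\|K_\mu f\|_\mu=E\Big[(1-\beta)\frac{\beta_0^\mu\,Sf}{r^\mu}\Big]=\|f\|_\mu-E\Big[\frac{\beta\,\beta_0^\mu\,Sf}{r^\mu}\Big],$$

where the second equality uses (2.3) and the symmetry of $W^\mu$. Choose $k\ge2$ with $p_k>0$. On the event $\nu=k$, we have $\beta\ge\beta_2/(m+k)$, $r^\mu\le m+k$ and $Sf\ge f(\mathbb T_1)$. The subtracted term is therefore at least

$$\frac{p_k}{(m+k)^2}\,E\beta\cdot E\beta^\mu\cdot Ef\ \ge\ a\|f\|_\mu,$$

with $a\in(0,1)$ independent of $\mu$. This proves the claim.

By (2.4), the norm of $K_\mu^n$ on $L^1$ is $O((1-a)^n)$, uniformly in $\mu$. Each $b^\mu$ is a bounded function and $g_\mu\le1/\mu$. Therefore

$$b^\mu=\sum_{n\ge0}K_\mu^ng_\mu,$$

and the series converges in $L^1$ uniformly in $\mu$. In particular, $Eb^\mu$ is bounded. Thus $\beta^\mu\to\beta$ in $L^1$ as $\mu\to\lambda$, and by monotonicity the convergence also holds a.s., simultaneously for all subtrees of $\mathbb T$.

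Now $K_\mu^ng_\mu$ is a sum, over the vertices at level $n$, of terms bounded by $\mu^{-n-1}$. Since $m<\infty$, dominated convergence gives $K_\mu^ng_\mu\to K_\lambda^ng_\lambda$ in $L^1$. Hence $b^\mu\to\sum_nK_\lambda^ng_\lambda$ in $L^1$. The partial sums of this series are the functions $b^{(n)}$. $\square$

Put $c:=Sb$. By (2.1), the derivative of $C$ in $L^1$ is $-c$. Also,

$$b=\frac{C+\lambda c}{(\lambda+C)^2}. \tag{2.5}$$

The ratio $b/\beta$ is the relative rate at which $\beta$ decreases. We study its average

$$\eta(t):=\frac{E[b\,e^{-t\beta}]}{E[\beta\,e^{-t\beta}]},\qquad t\ge0,$$

which emphasizes smaller values of $\beta$ as $t$ grows. Laplace transforms of conductances were used for a continuous model by Curien and Le Gall (2017).

We will repeatedly apply *Chebyshev's association inequality*: reweighting a probability measure on the line by a nondecreasing density cannot lower the mean of a nondecreasing function.

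LEMMA 2.2. *The function $\eta$ is nondecreasing and satisfies $1+\delta\eta>0$. Moreover,*

$$E[c\,e^{-tC}\mid\nu]=\eta(t)\,E[C\,e^{-tC}\mid\nu]. \tag{2.6}$$

PROOF. For integrable $f\ge0$, let $\eta_f(t):=E[fe^{-t\beta}]/E[\beta e^{-t\beta}]$. By independence of the subtrees,

$$E[Sf\cdot e^{-tC}\mid\nu]=\nu\,E[fe^{-t\beta}]\,\big(Ee^{-t\beta}\big)^{\nu-1}=\eta_f(t)\,E[Ce^{-tC}\mid\nu]. \tag{2.7}$$

Taking $f=b$ gives (2.6).

To prove that $\eta$ is nondecreasing, it suffices by Lemma 2.1 to show that if $\eta_f$ is nondecreasing, then so is $\eta_{f^+}$, where

$$f^+:=\frac{C+\lambda\,Sf}{(\lambda+C)^2}.$$

Expanding $e^{-t\beta}=e^{-t}\exp\big(\lambda t/(\lambda+C)\big)$ in a power series, we get

$$\eta_{f^+}(t)=\frac{\sum_{n\ge0}A_n(\lambda t)^n/n!}{\sum_{n\ge0}B_n(\lambda t)^n/n!}, \tag{2.8}$$

where

$$A_n:=E\frac{C+\lambda\,Sf}{(\lambda+C)^{n+2}},\qquad B_n:=E\frac{C}{(\lambda+C)^{n+1}}.$$

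Let $\sigma(du):=e^{-\lambda u}E[Ce^{-uC}]\,du$ on $(0,\infty)$. The identity $n!\,x^{-n-1}=\int_0^\infty u^ne^{-xu}du$ and (2.7) give

$$B_n=\int\frac{u^n}{n!}\,\sigma(du),\qquad A_n=\int\big(1+\lambda\eta_f(u)\big)\frac{u^{n+1}}{(n+1)!}\,\sigma(du).$$

Thus $A_n/B_{n+1}$ is the mean of $1+\lambda\eta_f$ under the probability measure proportional to $u^{n+1}\sigma(du)$. By Chebyshev's inequality, it is nondecreasing in $n$. The ratio $B_{n+1}/B_n$ is also nondecreasing, by the Cauchy–Schwarz inequality applied to the definition of $B_n$. Hence their product $A_n/B_n$ is nondecreasing.

By (2.8), $\eta_{f^+}(t)$ is the mean of $A_n/B_n$ with weights proportional to $B_n(\lambda t)^n/n!$. Raising $t$ multiplies these weights by an increasing function of $n$. So $\eta_{f^+}$ is nondecreasing, as required.

It remains to check that $1+\delta\eta>0$ when $\lambda<1$. If $f\le\beta/(1-\lambda)$, then

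$$f^+\le\frac{\beta}{(1-\lambda)(\lambda+C)}\le\frac{\beta}{1-\lambda}$$

by (2.2). By induction, $(1-\lambda)b\le\beta/(\lambda+C)\le\beta$. The last inequality is strict when $\nu\ge2$, because then $C\ge2(1-\lambda)$. Therefore $(1-\lambda)\eta<1$. $\square$

**3. Dimension of harmonic measure.** Let $\widehat P$ be the law of $(\mathbb T,\mathbb T_0)$ biased by $W$, so that $\widehat E[X]=E[WX]/E[W]$. We use the following result. Its ergodicity statement rests on Proposition 5.2 of Lyons, Pemantle and Peres (1995).

THEOREM 3.1 [Lin (2019); Rousselin (2018), Theorem 4.1]. *Let $p_0=0$, $1<m<\infty$ and $0<\lambda<m$. The law of $\mathbb T$ under $\widehat P$ is stationary and ergodic for the Markov chain of subtrees rooted at $\Xi_0,\Xi_1,\ldots$, and*

$$d(\lambda)=\widehat E\log(\lambda+C). \tag{3.1}$$

Since $\widehat P$ and $P$ are equivalent, the ergodic theorem also gives

$$\pi_\lambda(k)=\frac{p_k\,w_k(\lambda)}{E[W]},\qquad\text{where }w_k(\lambda):=E[W\mid\nu=k]. \tag{3.2}$$

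Write $b_0=b(\mathbb T_0)$ and define

$$Y:=\frac1r\Big(1+(\delta+C)\frac{b_0}{\beta_0}+(\delta+\beta_0)\frac cC\Big)\ \ge0.$$

This is the relative rate at which $W$ decreases in $\lambda$.

LEMMA 3.2. *The functions $d$ and $w_k$, for $p_k>0$, are differentiable, and*

$$d'(\lambda)=-\widehat{\mathrm{Cov}}\big(\log(\lambda+C),\,Y\big),\qquad \frac{w_k'(\lambda)}{w_k(\lambda)}=-\widehat E[Y\mid\nu=k].$$

PROOF. Regard $W$ as a function of the three real variables $(\lambda,\beta_0,C)$. Its domain is the convex set where $\lambda$ lies in a given compact subinterval of $(0,m)$, $0<\beta_0\le1$, $C>0$, and $\beta_0,C\ge1-\lambda$. The partial derivatives are

$$-\frac{\beta_0C}{r^2},\qquad\frac{C(\delta+C)}{r^2},\qquad\frac{\beta_0(\delta+\beta_0)}{r^2}.$$

Each has absolute value at most 1, and the third is also at most $m/C^2$. Hence the first two partial derivatives of $W\log(\lambda+C)$ are $O(1+C)$, and the third is bounded.

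Since $C\le\nu$ at every bias, the difference quotients of $W$ and of $W\log(\lambda+C)$ between biases $\lambda$ and $\mu$ are bounded by a constant times $\nu(1+b^\mu(\mathbb T_0))+Sb^\mu$. By Lemma 2.1 and the independence of $\nu$ and $\mathbb T_0$, this bound converges in $L^1$ as $\mu\to\lambda$. The difference quotients converge in probability, so they converge in $L^1$. We may thus differentiate under the expectation.

The derivative of $W$ is $-WY$. This gives the formula for $w_k'$, and by (3.1),

$$d'(\lambda)=\widehat E\,\frac{1-c}{\lambda+C}-\widehat{\mathrm{Cov}}\big(\log(\lambda+C),Y\big).$$

The first term vanishes. Indeed, (2.5) gives

$$\frac{1-c}{\lambda+C}=\frac b\beta-\frac cC.$$

By (2.3) with $f=b$, followed by the symmetry of $W$,

$$E\Big[W\frac cC\Big]=E\Big[\frac{\beta_0c}r\Big]=E\Big[\frac{b_0C}r\Big]=E\Big[W\frac{b_0}{\beta_0}\Big]=E\Big[W\frac b\beta\Big].$$

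These expectations are finite, since $C/r\le1$. $\square$

Next we compare $Y$ with a function of $r$ alone. For $x$ in the interval $J:=\{x>0:x+\delta\ge0\}$, define

$$\bar\eta(x):=\int_0^\infty se^{-s}\,\eta(s/x)\,ds,\qquad \Psi(x):=\frac1x+\Big(1+\frac\delta x\Big)\bar\eta(x).$$

By (2.2), $r\in J$. The integral is finite. To see this, let $\beta_*$ be the essential infimum of $\beta$. The numerator of $\eta(t)$ is at most $e^{-t\beta_*}Eb$, and its denominator is $e^{-t\beta_*+o(t)}$, so $\eta(t)\le e^{o(t)}$.

LEMMA 3.3. *The function $\Psi$ is positive and strictly decreasing on $J$. For every $u\ge0$,*

$$\widehat E[e^{-uC}\,Y\mid\nu]\ \ge\ \widehat E[e^{-uC}\,\Psi(r)\mid\nu], \tag{3.3}$$

*with equality when $u=0$.*

PROOF. Positivity is clear. By Lemma 2.2, $\bar\eta$ is nonincreasing and $1+\delta\bar\eta>0$. So for $x<y$ in $J$,

$$\Psi(x)\ \ge\ \bar\eta(y)+\frac{1+\delta\bar\eta(y)}x\ >\ \bar\eta(y)+\frac{1+\delta\bar\eta(y)}y=\Psi(y).$$

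Since $r^{-2}=\int_0^\infty te^{-tr}dt$,

$$E[We^{-uC}Y\mid\nu]=\int_0^\infty t\,E\Big[\big(\beta_0C+b_0C(\delta+C)+c\,\beta_0(\delta+\beta_0)\big)e^{-tr-uC}\,\Big|\,\nu\Big]dt.$$

All three terms are nonnegative, and the exponential factors as $e^{-t\delta}e^{-t\beta_0}e^{-(t+u)C}$. In the second term, integrate over $\mathbb T_0$ first. By the definition of $\eta$, we may replace $b_0$ by $\eta(t)\beta_0$. In the third term, integrate over $\mathbb T$ first. By (2.6), we may replace $c$ by $\eta(t+u)C$. The integral becomes

$$\int_0^\infty t\,E\Big[\beta_0C\big(1+\eta(t)(\delta+C)+\eta(t+u)(\delta+\beta_0)\big)e^{-tr-uC}\,\Big|\,\nu\Big]dt.$$

Now $\eta(t+u)\ge\eta(t)$, $\delta+\beta_0\ge0$ and $\beta_0C=Wr$. The last expression is therefore at least

$$E\Big[We^{-uC}\,r\int_0^\infty te^{-tr}\big(1+(\delta+r)\eta(t)\big)dt\ \Big|\ \nu\Big]=E[We^{-uC}\Psi(r)\mid\nu],$$

with equality when $u=0$. Dividing by $E[W\mid\nu]$ gives (3.3). $\square$

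Both theorems will follow from Lemma 3.3 and one more application of Chebyshev's inequality.

LEMMA 3.4. *Let $A>0$ and $R\in J$ be random variables such that $A/R$ and $A\Psi(R)/R$ are integrable. Then for every $x>0$,*

$$\frac{E[A\,\Psi(R+x)/(R+x)]}{E[A/(R+x)]}\ <\ \frac{E[A\,\Psi(R)/R]}{E[A/R]}.$$

PROOF. The left side strictly increases if $\Psi(R+x)$ is replaced by $\Psi(R)$. Both sides are then weighted means of the decreasing function $\Psi(R)$. The ratio of the left weight to the right weight is $R/(R+x)$, which increases with $R$. $\square$

PROOF OF THEOREM 1.1. Put

$$\varphi(x):=\log\Big(1+\frac x\lambda\Big)=\int_0^\infty(1-e^{-ux})\,e^{-\lambda u}\,\frac{du}u.$$

By Lemma 3.3, $\widehat EY=\widehat E\Psi(r)<\infty$, and for every $u\ge0$,

$$\widehat E[(1-e^{-uC})Y]\le\widehat E[(1-e^{-uC})\Psi(r)].$$

Integrating in $u$ gives $\widehat E[\varphi(C)Y]\le\widehat E[\varphi(C)\Psi(r)]$. Since $\varphi(C)$ and $\log(\lambda+C)$ differ by a constant, Lemma 3.2 yields

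$$d'(\lambda)\ \ge\ \widehat E\varphi(C)\cdot\widehat EG(C)-\widehat E[\varphi(C)G(C)], \tag{3.4}$$

where $G(C)=\widehat E[\Psi(r)\mid C]$. Explicitly, for $y\in J$,

$$G(y)=\frac{E[\beta_0\,\Psi(\delta+\beta_0+y)/(\delta+\beta_0+y)]}{E[\beta_0/(\delta+\beta_0+y)]}.$$

Lemma 3.4, with $A=\beta_0$ and $R=\delta+\beta_0+y\ge y$, shows that $G$ is strictly decreasing. The function $\varphi$ is strictly increasing. The right side of (3.4) equals

$$\tfrac12\,E\big[(\varphi(X)-\varphi(X'))(G(X')-G(X))\big],$$

where $X$ and $X'$ are independent and have the law of $C$ under $\widehat P$. This is strictly positive unless $C$ is a.s. constant. In that case $\beta$ would be a positive constant, and (2.1) would force $\nu$ to be constant. We conclude that $d'(\lambda)>0$.

For completeness, we check the limits at the endpoints. As $\lambda\to0$, (2.2) gives $\beta\to1$, whence $C\to\nu$ and $W\to1$. For $\lambda\le1$ we have $0\le\log(\lambda+C)\le\log(1+\nu)$, so $d(\lambda)\to E\log\nu$ by dominated convergence. At the other end, $d(\lambda)\ge\log\lambda$ by (3.1), while $d(\lambda)\le\log m$ because the whole boundary has dimension at most $\log m$. Hence $d(\lambda)\to\log m$ as $\lambda\to m$. $\square$

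PROOF OF THEOREM 1.2. Let $\beta_0,\beta_1,\ldots$ be independent copies of $\beta$, and put $r_k:=\delta+\beta_0+\cdots+\beta_k$. Lemma 3.2, the case $u=0$ of Lemma 3.3 and the exchangeability of $\beta_1,\ldots,\beta_k$ give

$$-\frac{w_k'}{w_k}=\widehat E[\Psi(r)\mid\nu=k]=\frac{E[\beta_0\beta_1\Psi(r_k)/r_k]}{E[\beta_0\beta_1/r_k]}. \tag{3.5}$$

For $j<k$, write $r_k=r_j+Z$, where $Z=\beta_{j+1}+\cdots+\beta_k>0$ is independent of $\beta_0,\ldots,\beta_j$. Apply Lemma 3.4 with $A=\beta_0\beta_1$, $R=r_j$ and $x=Z$. In view of (3.5) for $j$, it gives

$$E\Big[\frac{\beta_0\beta_1\Psi(r_k)}{r_k}\,\Big|\,Z\Big]\ <\ -\frac{w_j'}{w_j}\;E\Big[\frac{\beta_0\beta_1}{r_k}\,\Big|\,Z\Big].$$

Taking expectations, we get $w_k'/w_k>w_j'/w_j$. By (3.2), the ratio $\pi_\lambda(k)/\pi_\lambda(j)$ is strictly increasing. Stochastic monotonicity follows from Chebyshev's inequality. $\square$

REMARK 3.5. Percolation on a regular tree lowers the dimension of harmonic measure, but on other trees it can have the opposite effect. Take $\lambda=1$. Let $\nu=N$ with probability $\varepsilon=N^{-1/2}$, and $\nu=2$ otherwise. The tree contains a binary tree, so $C\ge1$, $\beta_0\ge1/2$ and $1/3\le W\le1$. By (3.1), $d(1)\le3E\log(1+\nu)$, which stays bounded as $N\to\infty$.

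Now keep each edge with probability $1/4$. The probability $s$ that the cluster of the root is infinite satisfies $s\le\varepsilon+s/2$, so $s\le2\varepsilon$. Vertices that have $N$ children in $\mathbb T$, joined by open edges, form a branching process with $\mathrm{Binom}(N,\varepsilon/4)$ offspring, whose survival probability tends to 1. So if the root has $N$ children, then with probability tending to 1 at least $\sqrt N/8$ of them lie in the backbone of its cluster. Given that the cluster is infinite, its root therefore has at least $\sqrt N/8$ children in the backbone with probability at least $1/2-o(1)$. By Theorem 1.1, harmonic measure on the cluster has dimension

$$d(1)>d(0)\ge\big(\tfrac14-o(1)\big)\log N,$$

which is unbounded.
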